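\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\Sym{{\rm Sym}}
\def\Ind{{\rm Ind}}
\def\Gal{{\rm Gal}}
\def\N{{\rm N}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cC{{\mathcal C}}
\def\cU{{\mathcal U}}
\def\cL{{\mathcal L}}
\def\ft{{\mathfrak t}}
\def\fa{{\mathfrak a}}
\def\fp{{\mathfrak p}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{Sums of Hecke eigenvalues along binary cubic and quartic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

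\begin{abstract}
We estimate sums of the Hecke eigenvalues of a cusp form on $\GL_2$ over the values of a binary form. In degree three we prove an asymptotic formula whose remainder, for tempered forms, is of square-root size. In degree four we obtain a power saving.
\end{abstract}

\section{Introduction}

The Hecke eigenvalues of a cusp form are expected to cancel along the values of a polynomial. A power saving is classical in degree one, and quadratic polynomials are treated by Blomer~\cite{Blomer} and Templier--Tsimerman~\cite{TT}. In this paper we prove such cancellation for binary forms of degree three and four.

Let $\pi$ be a cuspidal automorphic representation of $\GL_2$ over $\Q$ whose central character $\omega$ has finite order. Let $\sum\lambda(m)m^{-s}$ be its $L$-series. We put $\lambda(-m)=\lambda(m)$, and $\lambda(r)=0$ if $r$ is zero or is not an integer. Fix $0\le\vartheta\le 7/64$ such that the local roots at every prime $p$ have absolute value at most $p^\vartheta$. This is possible by Kim--Sarnak~\cite{Kim}, and we may take $\vartheta=0$ if $\pi$ is holomorphic or dihedral.

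Let $F\in\Q[x,y]$ be a form of degree $n\in\{3,4\}$ with nonzero discriminant. Let $w$ be a smooth function with compact support in $\{F\ne0\}\subset\R^2$. We are interested in
\[
\cS(X):=\sum_{x,y\in\Z}\lambda\bigl(F(x,y)\bigr)\,w\Bigl(\frac xX,\frac yX\Bigr).
\]
There are $O(X^2)$ terms. Implied constants may depend on $\pi$, $F$, $w$ and $\epsilon$.

For the divisor function in place of $\lambda$, asymptotics are due to Greaves~\cite{Greaves} in degree three and to Daniel~\cite{Daniel} in degree four. Leung and Pandey~\cite{LP} recently obtained a power saving remainder for $x^4+y^4$, and they state the expectation that the same holds for cusp forms. For cusp forms, products of three linear forms are well understood, see \cite{Lin,HKLW}. For irreducible $F$, the strongest result we know of is the bound $O(X^2(\log X)^{-0.066})$ of Woo~\cite{Woo}. It holds with absolute values inside the sum, provided that $\pi$ is tempered and remains cuspidal over the splitting field of $F$.

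We need a similar cuspidality condition. Let $A=\prod_iK_i$ be the \'etale $\Q$-algebra of the zeros of $F$. A \emph{weak base change} of $\pi$ to $K_i$ is an automorphic representation whose Satake parameters, at almost every prime $\fp\mid p$, are the $[\F_\fp:\F_p]$-th powers of those of $\pi_p$. We assume:
\begin{itemize}
\item[(H)] $\pi$ has a cuspidal weak base change $\Pi_i$ to each field $K_i$.
\end{itemize}
We show in Section~\ref{s:bc} that (H) holds whenever $\pi$ remains cuspidal over the splitting field of $F$. In particular it holds for \emph{every} $F$ unless $\pi$ is dihedral, tetrahedral or octahedral. This includes all holomorphic newforms of weight at least two without complex multiplication.

\begin{theorem}\label{th:cubic}
Let $n=3$ and assume {\rm (H)}. There is a constant $c=c(\pi,F,w)$ such that
\[
\cS(X)=c\,X^{3/2}+O\bigl(X^{1+3\vartheta+\epsilon}\bigr).
\]
We have $c=0$ if $\omega^3\neq1$, and also if $\omega^3=1$ and $L(\frac12,\Sym^3\pi)=0$.
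\end{theorem}

The constant $c$ is a triple product period. If $\pi$ is holomorphic of level one and weight $k$, then $\Sym^3\pi$ has root number $i^{3k-2}i^k=-1$. Hence $\cS(X)\ll X^{1+\epsilon}$ for every $F$ as above, which is square-root cancellation.

In his conditional work on primes of the form $ax^2+by^3$, Merikoski~\cite[Conjecture ${\rm C}_a(\varepsilon)$]{Mer} predicts square-root cancellation for $F=(c_1x^3-c_2y^3)/a$. His eigenvalues come from an unramified Hecke character $\psi$ of a real quadratic field $E$, with $\psi$ trivial on the ideles of $\Q$. Suppose that $\psi^2\ne1$, so that the induced representation $\pi$ is cuspidal. If $L$ is the splitting field of $F$, then the maximal abelian subextension of $EL/E$ is $E(\sqrt{-3})$. Its character is odd at the real places, so it is not $\psi^2$. Hence $\pi$ remains cuspidal over $L$. Since $\omega$ is the quadratic character of $E$, Theorem~\ref{th:cubic} gives $\cS(X)\ll X^{1+\epsilon}$. This proves the predicted exponent for smooth sums with $\psi$ and $F$ fixed. The full conjecture also asks for sharp cutoffs and for uniformity in $\psi$ and $F$. We do not obtain these, and so we deduce nothing about primes.

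Next we turn to quartic forms, where the Ramanujan conjecture is again not needed.

\begin{theorem}\label{th:quartic}
Let $n=4$ and assume {\rm (H)}. Then $\cS(X)\ll X^{2-1/300}$.
\end{theorem}

When $F$ splits, we may use a different cusp form for each factor. The next result applies for instance to four-term arithmetic progressions.

\begin{theorem}\label{th:linear}
Let $\lambda_1,\dots,\lambda_4$ be the Hecke eigenvalues of four representations such as $\pi$. Let $l_1,\dots,l_4\in\Z[x,y]$ be pairwise non-proportional linear forms, and let $w$ be as above with $F=l_1l_2l_3l_4$. Then
\[
\sum_{x,y\in\Z}w\Bigl(\frac xX,\frac yX\Bigr)\prod_{i=1}^4\lambda_i\bigl(l_i(x,y)\bigr)\ll X^{2-1/300}.
\]
\end{theorem}

For tempered forms, the smoothing can be removed.

\begin{corollary}\label{cor:sharp}
There is an absolute constant $\delta>0$ such that, if $n\in\{3,4\}$, $\vartheta=0$ and {\rm (H)} holds, then
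$\sum_{1\le x,y\le X}\lambda(F(x,y))\ll X^{2-\delta}$.
\end{corollary}

We now outline the proofs. The form $F$ is a multiple of the norm form of $A$ restricted to a plane. That base change is relevant here is observed in \cite{LP,Woo}. In Section~\ref{s:setup} we express $X^{-n/2}\cS(X)$ through averages of cusp forms on $\SL_2$ over $A$ along unipotent tori of dimension $n-2$. Cusp forms are bounded, and this already gives $\cS(X)\ll X^{n/2}$. For $n=3$ the torus is a closed horocycle on a modular curve. Theorem~\ref{th:cubic} then follows from the equidistribution of such horocycles, which goes back to Sarnak~\cite{Sarnak}.

For $n=4$ the bound $X^{n/2}$ is exactly on the borderline. We replace the torus by its rational points of certain denominators, following Jutila~\cite{Jutila}. We take the denominators to be products of two primes, as Munshi does in~\cite{Munshi}. Automorphy leads to a dual sum over all integral binary cubic forms, weighted by their traces of Frobenius. The appearance of these traces was discovered by Leung and Pandey~\cite{LP}, who use the delta method of~\cite{LRV} and Rankin--Selberg theory. We use only that the traces have mean zero as the cubic form varies, in the quantitative form given by the large sieve.

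We do not determine when $c\neq0$. It would be interesting to do so, and to treat forms of degree five, for which our method gives nothing.

\section{General setup for binary forms of degree $n$}\label{s:setup}

In this section we reduce the study of $\cS(X)$ to that of certain unipotent periods. We write $e(x)=e^{2\pi ix}$ and
\[
u(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad
d_X=\begin{pmatrix}X^{-1/2}&0\\0&X^{1/2}\end{pmatrix}.
\]

\subsection{The algebra of a binary form}

After a change of variables in $\SL_2(\Z)$, we may assume that $F(1,0)\neq0$. Rescaling a root of $F(T,1)$, we find a monic separable $f\in\Z[T]$ of degree $n$ with the following properties. Put $R=\Z[T]/(f)=\Z[\xi]$, so that $A=R\otimes\Q$, and put $V=\Q+\Q\xi$. Then there are $\kappa\in\Q^\times$ and an isomorphism $\iota:\Q^2\to V$ such that
\[
F=\kappa\,\N\circ\iota,\qquad \Lambda:=\iota(\Z^2)\subset R.
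\]
Here $\N$ is the norm of $A$. Subscripts $p$ and $\R$ denote completions, and $\cO$ is the maximal order of $A$. An \emph{ideal} is an ideal $\ft\subset\cO$ of finite index $\N\ft$. We let $m(\ft)\le\N\ft$ be the least positive integer in $\ft$.

Let $\ell(\alpha)$ be the coefficient of $\xi^{n-1}$ in $\alpha\in A$. The pairing $\ell(\alpha\beta)$ is unimodular on $R$. The orthogonal complement $U$ of $V$ is spanned by $1,\dots,\xi^{n-3}$, and we put $U_\Z=U\cap R$.

Let $\Gamma(M)$ be the kernel of $\SL_2(R)\to\SL_2(R/MR)$. For a smooth function $\phi$ on $\Gamma(M)\backslash\SL_2(A_\R)$, let $\|\phi\|_k$ be the sum of the sup norms of its right derivatives of order at most $k$. Let $\cC(M)$ be the space of $\phi$ for which all these norms are finite and
\begin{equation}\label{eq:cusp}
\int_{A_\R/MR}\phi(\gamma u(z)g)\,dz=0\qquad(\gamma\in\SL_2(R),\ g\in\SL_2(A_\R)).
\end{equation}
All tori carry their probability measure. We define
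\[
I_X(\phi):=\int_{U_\R/U_\Z}\phi\bigl(u(Mz)d_X\bigr)\,dz.
\]
This is the mean of $\phi(u(z)d_X)$ over $z\in U_\R$, so it does not depend on the choice of $M$.

\subsection{Kirillov functions}

Let $\Pi=\otimes_i\Pi_i$, viewed as a cuspidal representation of $\GL_2(\A_A)$. Its central character is $\omega\circ\N$. Let $\psi_0$ be the standard character of $\A/\Q$, with $\psi_{0,\infty}=e$. Every smooth $\varphi\in\Pi$ is bounded together with its derivatives, and has a Fourier expansion
\begin{equation}\label{eq:fourier}
\varphi(u(z)a(y))=\sum_{\alpha\in A^\times}W(\alpha y)\,\psi_0(\ell(\alpha z)).
\end{equation}
The function $W$ on $\A_A^\times$ is the \emph{Kirillov function} of $\varphi$, and it determines $\varphi$.

Fix a finite set $S$ of primes such that for $p\notin S$ the following hold: $p$ does not divide the discriminant of $f$, the number $\kappa$ is a $p$-adic unit, $\Lambda_p=\Z_p+\Z_p\xi$, and $\Pi_p$ is the base change of the unramified representation $\pi_p$. For such $p$, the spherical Kirillov function is
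\[
W_p^\circ(y)=\lambda_\Pi(y\cO_p)\,|\N y|_p^{1/2}.
\]
Here $\lambda_\Pi$ denotes the Hecke eigenvalues of $\Pi$, extended by zero to non-integral ideals.

At every place, the Kirillov model contains all smooth compactly supported functions; see \cite[\S3]{JS} and \cite{BH}. Thus $W_\infty\prod_{p\in S}W_p\prod_{p\notin S}W_p^\circ$ is the Kirillov function of a smooth vector of $\Pi$ for all $W_\infty\in C_c^\infty(A_\R^\times)$ and $W_p\in C_c^\infty(A_p^\times)$.

\subsection{From Hecke eigenvalues to unipotent periods}

The numbers $\lambda(\N\alpha)$ and $\lambda_\Pi(\alpha\cO)$ may differ when $\alpha\in\Lambda$ is imprimitive or divisible by a bad prime. We correct for this by translating a few fixed cusp forms.

\begin{proposition}\label{p:reduction}
Assume {\rm (H)}. There are an integer $M_0\geq3$ and, for each ideal $\ft$, a number $b(\ft)$ and a function $\phi_\ft\in\cC(M_0m(\ft))$, with the following properties.
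\begin{itemize}
\item[{\rm (i)}] For all $X\ge1$, we have $\cS(X)=X^{n/2}\sum_\ft b(\ft)\,\N\ft^{-1/2}I_X(\phi_\ft)$.
\item[{\rm (ii)}] The function $\phi_\ft$ is invariant under those $\gamma\in\Gamma(M_0)$ whose lower left entry lies in $M_0m(\ft)R$. Moreover $\|\phi_\ft\|_k\ll_k1$, uniformly in $\ft$.
\item[{\rm (iii)}] The series $\sum_\ft|b(\ft)|\,\N\ft^{-1/2}m(\ft)^\sigma$ converges for $0\le\sigma<\frac12-3\vartheta$ if $n=3$, and for $0\le\sigma<\frac12-\vartheta$ if $n=4$.
\end{itemize}
\end{proposition}

\begin{proof}
For each prime $p$ and each ideal $\ft=t\cO_p$ of $\cO_p$, with a chosen generator $t$, we first construct $b_p(\ft)$ and $W_{p,\ft}$ such that
\begin{equation}\label{eq:local}
1_{\Lambda_p}(\alpha)\,\lambda\bigl(|\kappa\N\alpha|_p^{-1}\bigr)\,|\N\alpha|_p^{1/2}
=\sum_\ft b_p(\ft)\,\N\ft^{-1/2}\,W_{p,\ft}(\alpha/t)
\end{equation}
for all $\alpha\in V_p\cap A_p^\times$.

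Suppose that $p\in S$. Let $\Lambda_p'=\Lambda_p+\Z_p\xi^2+\dots+\Z_p\xi^{n-1}$, so that $\Lambda'_p\cap V_p=\Lambda_p$. We put
\[
b_p(\ft)=\lambda\bigl(|\kappa|_p^{-1}\N\ft\bigr),\qquad
W_{p,\ft}(y)=1_{\cO_p^\times}(y)\,1_{\Lambda_p'}(ty).
\]
Only $\ft=\alpha\cO_p$ can contribute to \eqref{eq:local}, and the identity follows. If $p^j\cO_p\subset\Lambda_p'$ with $j\geq1$, then every $W_{p,\ft}$ is invariant under $1+p^j\cO_p$. Hence only finitely many functions $W_{p,\ft}$ occur.

Suppose that $p\notin S$. If $\alpha=x-y\xi\in\Lambda_p$ is not divisible by $p$, then $\cO_p/\alpha\cO_p$ is a cyclic group. So $\alpha\cO_p=\fp^k$ with $k=0$ or $\fp$ of degree one, and $\lambda_\Pi(\fp^k)=\lambda(p^k)$. Define a function on ideals of $\cO_p$ by
\[
h(\fa)=\lambda(\N\fa)\ \text{ if } p\mid\fa,\qquad h(\fa)=\lambda_\Pi(\fa)\ \text{ otherwise}.
\]
Then $h(\alpha\cO_p)=\lambda(|\N\alpha|_p^{-1})$ for every $\alpha\in\Lambda_p\cap A_p^\times$. Define $b_p$ by the Dirichlet convolution $h=b_p*\lambda_\Pi$, and put $W_{p,\ft}=W_p^\circ$. Since $V_p\cap\cO_p=\Lambda_p$, this gives \eqref{eq:local}. As $h-\lambda_\Pi$ is supported on multiples of $p$, we have $b_p(\cO_p)=1$, and $b_p(\ft)=0$ for all other $\ft$ not divisible by $p$. The Dirichlet inverse of $\lambda_\Pi$ is supported on divisors of $p^2$. It follows that
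\begin{equation}\label{eq:bp}
b_p(\ft)\ll(1+v_p(\N\ft))^{n}\,\N\ft^{\vartheta},
\end{equation}
uniformly in $p$. The same bound holds for $p\in S$.

Next choose $W_\infty\in C_c^\infty(A_\R^\times)$ whose restriction to $V_\R$ is $w(\iota^{-1}\alpha)|\N\alpha|^{1/2}$. For an ideal $\ft$ of $\cO$, let $t$ be the finite idele of its chosen local generators, and put $b(\ft)=\prod_pb_p(\ft_p)$. Let $\varphi_\ft\in\Pi$ have Kirillov function $W_\infty\prod_pW_{p,\ft_p}$, and set
\[
\phi_\ft(g)=\varphi_\ft\bigl(g\,a(t)^{-1}\bigr)\qquad(g\in\SL_2(A_\R)).
\]
The $\varphi_\ft$ range over a finite set, which gives the bound in (ii). They are all fixed by the principal congruence subgroup of $\GL_2(\widehat\cO)$ of some level $M_0\ge3$. Conjugation by $a(t)$ multiplies the upper right entry of a matrix by $t$ and divides the lower left entry by $t$. This gives the invariance in (ii). Condition \eqref{eq:cusp} follows from cuspidality and strong approximation.

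The matrices $d_X$ and $a(X^{-1})$ differ by a positive scalar, which acts trivially on $\Pi$. Averaging \eqref{eq:fourier} over $z\in U_\R$ therefore yields
\[
I_X(\phi_\ft)=\sum_{\alpha\in V\cap A^\times}W_\infty(\alpha/X)\prod_pW_{p,\ft_p}(\alpha/t).
\]
For fixed $X$, only finitely many pairs $(\alpha,\ft)$ contribute. Now (i) follows from \eqref{eq:local}, the multiplicativity of $\lambda$, and the product formula for $\N\alpha$.

Finally, the series in (iii) is an Euler product. Each factor converges by \eqref{eq:bp}, because $\vartheta-\frac12+\sigma<0$. For $p\notin S$ write $\ft=p\ft'$, so that $\N\ft=p^n\N\ft'$ and $m(\ft)\le p\N\ft'$. The factor at $p$ is then $1+O(p^{n(\vartheta-1/2)+\sigma})$. In the stated ranges this exponent is less than $-1$.
\end{proof}

\section{Binary cubic forms}\label{s:cubic}

In this section we prove Theorem~\ref{th:cubic}. Here $U=\Q$, so $I_X(\phi)$ depends only on the restriction of $\phi$ to the diagonally embedded group $G=\SL_2(\R)$.

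\subsection{Closed horocycles}

We need the equidistribution of closed horocycles with an explicit dependence on the level. Let $\Gamma_m\subset\SL_2(\Z)$ consist of the matrices congruent to $1$ modulo $M_0$ whose lower left entry is divisible by $M_0m$. Its index is $O(m^{1+\epsilon})$, and its cusp $\infty$ has width $M_0$.

\begin{lemma}\label{l:horocycle}
Let $\phi$ be a smooth function on $\Gamma_m\backslash G$ with mean $\mu$. Then
\[
\int_0^1\phi(u(M_0x)d_X)\,dx=\mu+O\Bigl(\bigl(m^{1+\epsilon}/X\bigr)^{1/2}\|\phi\|_3\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $\mu=0$. Let ${\mathcal N}=u(\R)$ and $\phi_0(g)=\int_0^1\phi(u(M_0x)g)\,dx$. All $L^2$-norms below come from a fixed Haar measure on $G$.

For $h\in C_c^\infty({\mathcal N}\backslash G)$, let $E_h$ be the incomplete Eisenstein series for $\Gamma_m$ at $\infty$. Unfolding gives $\langle\phi,E_h\rangle=M_0\langle\phi_0,h\rangle$. For a congruence subgroup, the residual spectrum consists of the constants, and the intertwining operator is unitary on the unitary axis. The inner product formula \cite[\S4]{GJ} thus shows that the projection of $E_h$ to the functions of mean zero has norm $O(\|h\|_{L^2})$, uniformly in $m$. By duality,
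\[
\|\phi_0\|_{L^2({\mathcal N}\backslash G)}\ll\|\phi\|_{L^2(\Gamma_m\backslash G)}\ll m^{(1+\epsilon)/2}\|\phi\|_0.
\]
The same applies to each right derivative $D\phi$, which again has mean zero.

Left translation by $d_X$ multiplies measures on ${\mathcal N}\backslash G$ by $X$. Hence, for a fixed compact neighbourhood $\Omega$ of $1$ in $G$ and $D$ of order at most three,
\[
\int_\Omega|D\phi_0(d_Xg)|^2dg\ll X^{-1}m^{1+\epsilon}\|\phi\|_3^2.
\]
The Sobolev inequality on $\Omega$ completes the proof.
\end{proof}

Let $\mu_\ft$ be the mean of $\phi_\ft$ on $\Gamma_{m(\ft)}\backslash G$. Lemma~\ref{l:horocycle} and the trivial bound give
\[
I_X(\phi_\ft)=\mu_\ft+O\bigl((m(\ft)^{1+\epsilon}/X)^\sigma\bigr)\qquad(0\le\sigma\le\tfrac12).
\]
We insert this in Proposition~\ref{p:reduction}, with $\sigma$ slightly less than $\frac12-3\vartheta$. This proves the asymptotic formula of Theorem~\ref{th:cubic}, with
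\[
c=\sum_\ft b(\ft)\,\N\ft^{-1/2}\mu_\ft.
\]

\subsection{The main term}

It remains to prove that all $\mu_\ft$ vanish in the two cases stated. For $y\in\A^\times$, put
\[
\mu_\ft(y)=\int_{\SL_2(\Q)\backslash\SL_2(\A)}\varphi_\ft\bigl(g\,a(y)\,a(t)^{-1}\bigr)\,dg,
\]
using the probability measure. Strong approximation gives $\mu_\ft(1)=\mu_\ft$.

The function $\mu_\ft(y)$ is invariant under $\Q^\times$. It is also invariant under $\widehat\Z^\times$, because each $W_{p,\ft}$ is invariant under $\Z_p^\times$. Since $a(z^2)$ is the product of the scalar $z$ and an element of $\SL_2(\A)$, we have $\mu_\ft(yz^2)=\omega(z)^3\mu_\ft(y)$. Now $\A^\times=\Q^\times\widehat\Z^\times\R_{>0}$ and $\omega$ is trivial on $\R_{>0}$. Therefore $\mu_\ft(y)$ is constant, and it vanishes unless $\omega^3=1$.

Suppose that $\omega^3=1$. Then $\mu_\ft$ is proportional to the integral of a vector of $\Pi$ over $\A^\times\GL_2(\Q)\backslash\GL_2(\A)$. By Ichino's formula \cite[Theorem 1.1]{Ichino}, this integral vanishes identically on $\Pi$ if the triple product $L$-function $L(s,\Pi,r)$ vanishes at $\frac12$.

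Let $\rho$ be the two-dimensional Artin representation with $\zeta_A(s)=\zeta(s)L(s,\rho)$. It is dihedral or a sum of two characters, and so is automorphic. Decomposing the third tensor power of the standard representation of $\GL_2$ under $\GL_2\times S_3$, we obtain
\[
L^S(s,\Pi,r)=L^S(s,\Sym^3\pi)\,L^S(s,(\pi\otimes\omega)\times\rho).
\]
The last factor is holomorphic at $\frac12$. The local factors omitted from the other two $L$-functions are finite and nonzero at $\frac12$, by the bounds towards Ramanujan in \cite{KS}; see \cite[Lemma 2.1]{Ichino}. Hence $L(\frac12,\Sym^3\pi)=0$ implies $\mu_\ft=0$. This concludes the proof of Theorem~\ref{th:cubic}.

\section{Binary quartic forms}\label{s:quartic}

In this section $n=4$, so that $U=V$. We identify $U_\Z=\Z+\Z\xi$ with $\Z^2$. For $\beta=\sum_{i=0}^3\beta_i\xi^i\in R$, we write $|\beta|=\max|\beta_i|$. Our goal is the following estimate.

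\begin{proposition}\label{p:torus}
For all $M,X\ge1$ and $\phi\in\cC(M)$, we have
\[
I_X(\phi)\ll_{f,\epsilon} M^3X^{-1/32+\epsilon}\|\phi\|_{21}.
\]
\end{proposition}

We may assume that $\|\phi\|_{21}=1$ and that $X$ is large. We may also assume that $M\le X^{1/96}$, since otherwise the bound is trivial. Put
\[
P=X^{3/16},\qquad H=X^{1/2},\qquad Q=PH,\qquad Z=MX.
\]
Throughout the proof, $q$ runs over the products $pr$ of primes $p\in(P,2P]$ and $r\in(H,2H]$. In particular $(q,M)=1$.

\subsection{Approximation by rational points}

For an integer $d$, let $\cU_d$ be the set of $v\in U_\Z/dU_\Z$ that are invertible in $R/dR$. It is stable under multiplication by $(\Z/d\Z)^\times$. The set $\cU_p$ is obtained from $\F_p^2$ by removing the origin and at most four lines, on which $\N v=0$. Hence
\[
\cL:=\sum_q|\cU_q|\gg Q^3(\log X)^{-2}.
\]
Fix $\eta\in C_c^\infty(\R^2)$ with integral $1$, and define a function on $\R^2/\Z^2$ by
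\[
J(z)=\frac{Z^2}{\cL}\sum_q\ \sum_{\substack{v\in\Z^2\\ v\bmod q\,\in\,\cU_q}}\eta\bigl(Z(z-v/q)\bigr).
\]

\begin{lemma}\label{l:jutila}
We have $\|J-1\|_{L^2}\ll MX^{-1/32+\epsilon}$.
\end{lemma}

\begin{proof}
Put $C_d(h)=\sum_{v\in\cU_d}e(-h\cdot v/d)$. The Fourier coefficients of $J$ are $\widehat\eta(h/Z)\,\cL^{-1}\sum_qC_q(h)$, and the zeroth one is $1$. Stability under scalars gives $C_{pr}=C_pC_r$.

For $h=(h_0,h_1)$, let $f^*(h)=\N(h_1-h_0\xi)$. If $p\nmid h$ and $h$ is orthogonal modulo $p$ to one of the removed lines, then $p\mid f^*(h)$. Therefore $C_p(h)$ is $O(p^2)$ if $p\mid h$, is $O(p)$ if $p\nmid h$ and $p\mid f^*(h)$, and is $O(1)$ otherwise. The same holds for $r$.

If $f^*(h)\ne0$, then $O(\log2|h|)$ primes divide $f^*(h)$, and so
\[
\sum_q|C_q(h)|\ll Q\,(\log2|h|)^2\max\{d\le4Q:\ d\mid h\}.
\]
The $h\neq0$ with $f^*(h)=0$ lie on at most four lines, and for them the sum is $O(Q^2(\log2|h|)^2)$. For each $d$, the sum of $|\widehat\eta(h/Z)|^2(\log2|h|)^4$ over the nonzero multiples $h$ of $d$ is $O(X^\epsilon Z^2/d^2)$. Parseval's identity now gives
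\[
\|J-1\|_{L^2}^2\ll X^\epsilon\cL^{-2}\bigl(Z^2Q^3+ZQ^4\bigr)\ll M^2X^{-1/16+2\epsilon},
\]
as required.
\end{proof}

Since $\phi$ is bounded, it remains to estimate
\begin{equation}\label{eq:Itilde}
\widetilde I:=\int_{\R^2/\Z^2}J(z)\,\phi(u(Mz)d_X)\,dz
=\frac1\cL\sum_q\sum_{v\in\cU_q}\int_{\R^2}\eta(\zeta)\,\phi\bigl(u(Mv/q)\,d_X\,u(\zeta)\bigr)\,d\zeta.
\end{equation}

\subsection{The dual sum}

Given $v\in\cU_q$, lift it to $U_\Z$ and choose $\bar v\in R$ with $M^2v\bar v\equiv1\pmod{qR}$. Put
\[
\gamma=\begin{pmatrix}Mv&(M^2v\bar v-1)/q\\ q&M\bar v\end{pmatrix}\in\SL_2(R),\qquad
{\mathsf w}=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Multiplying out, we find that
\begin{equation}\label{eq:bruhat}
u(Mv/q)\,d_X=\gamma\,u(-M\bar v/q)\,d_{q^2/X}\,{\mathsf w}.
\end{equation}
Modulo $M$, the matrix $\gamma$ depends only on the class $j$ of $q$, and it is congruent to some $\gamma_j\in\SL_2(\Z)$. Define
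\[
\phi_j(g)=\int_{\R^2}\eta(\zeta)\,\phi\bigl(\gamma_j\,g\,{\mathsf w}\,u(\zeta)\bigr)\,d\zeta.
\]
This function is invariant under $\Gamma(M)$, and $\|\phi_j\|_{21}\ll1$. As $R$ is self-dual, we may expand
\[
\phi_j(u(z)d_Y)=\sum_{\beta\in R}c_j(\beta,Y)\,e\bigl(\ell(\beta z)/M\bigr).
\]
We have $c_j(0,Y)=0$ by \eqref{eq:cusp}. A derivative in $z$ is $Y$ times a right derivative, and $Y\partial_Y$ is a right derivative. So Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_\beta\Bigl(1+\frac{|\beta|}{MY}\Bigr)^{40}\Bigl(|c_j(\beta,Y)|^2+|Y\partial_Yc_j(\beta,Y)|^2\Bigr)\ll1.
\end{equation}

Insert \eqref{eq:bruhat} and this expansion in \eqref{eq:Itilde}, and rescale $v$ by $-M^2$. We obtain
\[
\widetilde I=\frac1\cL\sum_{j\bmod M}\ \sum_{q\equiv j}\ \sum_{\beta\neq0}c_j(\beta,q^2/X)\,T_q(\beta),
\qquad T_d(\beta):=\sum_{v\in\cU_d}e\bigl(\ell(\beta v^{-1})/d\bigr).
\]
Here $q^2/X\in[P^2,16P^2]$ and $MP^2\le HX^{-1/9}$. By \eqref{eq:parseval}, Cauchy--Schwarz and the bound $|T_q|\le|\cU_q|$, the terms with $|\beta|\ge H$ contribute $O(H^2X^{-20/9})=O(X^{-1})$.

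\subsection{Averaging over binary cubic forms}

We identify $\beta$ with the binary cubic form $\beta(x,y)=\sum_i\beta_ix^iy^{3-i}$. As before, $T_{pr}=T_pT_r$.

\begin{lemma}\label{l:sums}
{\rm (i)} If $0<|\beta|<H$, then $|T_r(\beta)|\le3r$.

{\rm (ii)} For any set ${\mathcal P}$ of primes in $(P,2P]$ and any $B\ge P^2$, we have
\[
\sum_{|\beta|\le B}\Bigl|\sum_{p\in{\mathcal P}}T_p(\beta)\Bigr|^2\ll B^4P^3.
\]
\end{lemma}

\begin{proof}
(i) The set $\cU_r$ is a union of at most $r+1$ punctured lines. They are spanned by $1$ and by the elements $x-\xi$ with $f(x)\neq0$ in $\F_r$. The line spanned by $v$ contributes $r-1$ to $T_r(\beta)$ if $\ell(\beta v^{-1})=0$, and $-1$ otherwise.

We have $\ell(\beta)=\beta(1,0)$. Moreover $(\beta(x,1)-\beta)/(x-\xi)$ is a polynomial of degree at most two in $\xi$, while $f(x)/(x-\xi)$ is monic of degree three. Hence
\[
\ell\bigl(\beta/(x-\xi)\bigr)=\beta(x,1)/f(x).
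\]
The lines contributing $r-1$ thus correspond to zeros of $\beta$ in $\P^1(\F_r)$. There are at most three, since $\beta\not\equiv0\pmod r$.

(ii) Since $\ell$ is unimodular, the characters $\beta\mapsto e(\ell(\beta v^{-1})/p)$, for $p\in{\mathcal P}$ and $v\in\cU_p$, are distinct and of exact order $p$. They give $O(P^3)$ points of $\R^4/\Z^4$ at mutual distance at least $(2P)^{-2}$. The large sieve in four dimensions \cite{Huxley} bounds the left-hand side by $O((B+P^2)^4P^3)$.
\end{proof}

\begin{remark}
If $\beta$ is separable modulo $p$ and shares no zero with $f$, the proof of {\rm (i)} shows that $T_p(\beta)/p$ is, up to $O(1/p)$, the number of zeros of $\beta$ in $\P^1(\F_p)$ minus one. This is the trace of Frobenius on the two-dimensional Artin representation attached to $\beta$.
\end{remark}

We now finish the proof of Proposition~\ref{p:torus}. Fix $j$ and $r$, and consider
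\begin{equation}\label{eq:inner}
\sum_{0<|\beta|<H}T_r(\beta)\sum_{p:\ pr\equiv j}c_j(\beta,p^2r^2/X)\,T_p(\beta).
\end{equation}
To separate the variables, we write
\[
c_j(\beta,p^2r^2/X)=c_j(\beta,P^2)+\int_{P^2}^{16P^2}1_{Y\le p^2r^2/X}\;Y\partial_Yc_j(\beta,Y)\,\frac{dY}Y.
\]
For each $Y$, the prime $p$ now runs over a set that does not depend on $\beta$.

Let $B_i=2^iMP^2$. We split the sum over $\beta$ into the ranges $|\beta|\le B_0$ and $B_{i-1}<|\beta|\le B_i$ for $i\geq1$. By Cauchy--Schwarz, \eqref{eq:parseval} and Lemma~\ref{l:sums}, the $i$th range contributes $O(H\,2^{-20i}B_i^2P^{3/2})$. Hence \eqref{eq:inner} is $O(M^2HP^{11/2})$.

There are at most $M$ classes $j$ and $O(H)$ primes $r$, so
\[
\widetilde I\ll X^\epsilon\,\frac{M^3H^2P^{11/2}}{H^3P^3}+X^{-1}\ll M^3X^{-1/32+\epsilon}.
\]
Together with Lemma~\ref{l:jutila}, this proves Proposition~\ref{p:torus}.

\subsection{Proofs of Theorems~\ref{th:quartic} and~\ref{th:linear} and Corollary~\ref{cor:sharp}}

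Proposition~\ref{p:torus} and the trivial bound give
\[
I_X(\phi_\ft)\ll\min\bigl(1,m(\ft)^3X^{-1/32+\epsilon}\bigr)\le m(\ft)^{1/3}X^{-1/288+\epsilon}.
\]
Since $\frac13<\frac12-\frac7{64}$, Theorem~\ref{th:quartic} follows from Proposition~\ref{p:reduction}.

For Theorem~\ref{th:linear} we have $A=\Q^4$, and we let $\Pi$ be the tensor product of the four given representations. There is $\alpha_0\in A^\times$ with $(l_1,\dots,l_4)=\alpha_0\iota$. Enlarge $S$ so that $\alpha_0$ is a unit and $\Pi$ is unramified outside $S$. For $p\notin S$, let $b_p$ be the indicator function of the unit ideal. For $p\in S$, put $b_p(t\cO_p)=\prod_i\lambda_i(|(\alpha_0t)_i|_p^{-1})$. With these choices, the proof of Proposition~\ref{p:reduction} applies to the sum in Theorem~\ref{th:linear}, and we conclude as above.

Finally, we prove Corollary~\ref{cor:sharp}. Let $0<\Delta<1$, and let $\mathcal B$ be the union of the boundary of $[0,1]^2$ and the real zero set of $F$. Choose $0\le w\le1$ supported on the points of the square at distance at least $\Delta$ from $\mathcal B$. We require that $w=1$ on the points of the square at distance at least $2\Delta$ from $\mathcal B$, and that its derivatives of order $k$ are $O(\Delta^{-k})$. Since $\vartheta=0$, the sum in the corollary differs from $\cS(X)$ by $O(X^\epsilon(\Delta X^2+X))$.

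The only dependence on $w$ in Proposition~\ref{p:reduction} is through $W_\infty$. We may choose $W_\infty$ supported in a fixed bounded set, with $|\N y|\gg\Delta^n$ on its support and with derivatives of order $k$ bounded by $\Delta^{-O(k+1)}$. The Lie algebra acts on the Kirillov model by differential operators with Laurent polynomial coefficients. The Petersson norm is proportional to the $L^2$-norm of the Kirillov function, and the sup norm of a cusp form is bounded by an $L^2$-Sobolev norm of fixed order (compare \cite{BH}). Hence $\|\phi_\ft\|_{21}\ll\Delta^{-C}$ for an absolute constant $C$.

It follows that $\cS(X)\ll\Delta^{-C}X^{2-1/300}$, where for $n=3$ we use only $|I_X(\phi)|\le\|\phi\|_0$. Taking $\Delta=X^{-1/(300(C+1))}$ proves the corollary.

\section{Base change to fields of degree at most four}\label{s:bc}

In this section we verify hypothesis (H). We use cyclic base change and induction of prime degree \cite{Langlands,AC}, their compatibility with the local Langlands correspondence \cite[Lemma VII.2.6]{HT}, and the weak base change for $\GL_2$ along an arbitrary cubic extension \cite{JPSS}. Subscripts denote base change.

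\begin{proposition}\label{p:bc}
Let $K$ be a number field of degree at most four with Galois closure $L$. If $\pi_L$ is cuspidal, then $\pi$ has a cuspidal weak base change to $K$.
\end{proposition}

Any weak base change to a subfield of $L$ is cuspidal. Indeed, otherwise $\pi_L$ would have the Satake parameters of a pair of Hecke characters almost everywhere, contrary to \cite{JS}. So only existence is in question, and the results above give it unless $\Gal(L/\Q)$ is $A_4$ or $S_4$.

Automorphic induction and base change for $A_4$-quartic extensions are studied by Wang~\cite{Wang}. We include a proof of what we need and claim no novelty for it. The use of the exterior square follows Martin~\cite{Martin}, and the passage to $S_4$ follows Tunnell~\cite{Tunnell}.

\begin{remark}
The hypothesis of Proposition~\ref{p:bc} holds unless $\pi$ is dihedral, tetrahedral or octahedral. Indeed, if $\pi$ is not dihedral and $\pi_L$ is not cuspidal, then the cuspidal representation $\Sym^2\pi$ loses its cuspidality in the tower of cyclic steps leading to $L$. This can happen only in the cubic step. So $\pi$ is tetrahedral over $\Q$ or over a quadratic field, and then it is tetrahedral or octahedral by the criteria of \cite{KS}.
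\end{remark}

\subsection{The group $A_4$}

Let $K/E$ be a quartic extension of number fields whose Galois closure $L/E$ has group $A_4$. Let $k\subset L$ be the cyclic cubic extension of $E$, and let $\nu$ be a cubic character attached to $k/E$. For a unitary Hecke character $\chi$ of $K$, put $\rho=\Ind_{W_K}^{W_E}\chi$. Its restriction to $W_L$ is a sum $\chi_1\oplus\dots\oplus\chi_4$.

We call $\chi$ \emph{regular} if the six products $\chi_i\chi_j$, $i<j$, are distinct, and if $\rho_v$ stays irreducible over $k_v$ at each place $v$ with decomposition group $A_4$.

\begin{lemma}\label{l:induction}
If $\chi$ is regular, then there is a cuspidal representation $\Xi$ of $\GL_4(\A_E)$ whose local parameter at every place $v$ is $\rho_v$.
\end{lemma}

\begin{proof}
The restriction $\rho|_{W_k}=\Ind_{W_L}^{W_k}\chi_1$ is irreducible, and $L/k$ is biquadratic. So this restriction corresponds to a cuspidal representation over $k$. That representation is Galois invariant, and descends to some $\Xi$. Twisting by a power of $\nu$, we arrange that $\Xi$ has central character $\det\rho$.

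Kim~\cite[Theorem A]{Kim} constructs an isobaric representation $\wedge^2\Xi$, which has the expected parameter at every place where $\Xi$ is not supercuspidal. Its base change to $k$ is the sum of three dihedral cuspidal representations. By regularity these are distinct, and $\Gal(k/E)$ permutes them cyclically. The base change of each cuspidal constituent of $\wedge^2\Xi$ is Galois invariant. Hence $\wedge^2\Xi$ is cuspidal while its base change is not, and so
\begin{equation}\label{eq:selftwist}
\wedge^2\Xi\cong\wedge^2\Xi\otimes\nu.
\end{equation}

Let $\sigma_v$ be the parameter of $\Xi_v$. It has the same determinant as $\rho_v$, and the same restriction over $k$. If $v$ splits in $k$, we are done. If the decomposition group is $A_4$, then regularity gives $\sigma_v=\rho_v\otimes\nu^i$, and the determinant gives $\nu^i=1$.

Otherwise the decomposition group has order three, and $\rho_v=a\oplus\Ind\,b'$ with characters $a$ of $E_v^\times$ and $b'$ of $k_v^\times$. If $b'$ is not Galois invariant, then $\sigma_v=a\nu^i\oplus\Ind\,b'$, and again $\nu^i=1$.

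If $b'$ is invariant, then $\rho_v=a\oplus b\oplus b\nu\oplus b\nu^2$ for some character $b$. In this case $\sigma_v=x_1\oplus\dots\oplus x_4$, with $x_1\in a\langle\nu\rangle$ and $x_2,x_3,x_4\in b\langle\nu\rangle$. By \eqref{eq:selftwist}, the multiset of the six products $x_ix_j$ is stable under multiplication by $\nu$.

If $a\notin b\langle\nu\rangle$, then $\{x_2x_3,x_2x_4,x_3x_4\}$ is itself stable, so $x_2,x_3,x_4$ are distinct. If $a\in b\langle\nu\rangle$ and the $x_i$ took at most two values, then some product would occur at least three times, contradicting stability. Either way $\sigma_v$ contains $b\oplus b\nu\oplus b\nu^2$, and the determinant shows that the remaining character is $a$.
\end{proof}

Now let $\pi'$ be a unitary cuspidal representation of $\GL_2(\A_E)$. Let $\Pi=\otimes\Pi_w$ be the admissible representation of $\GL_2(\A_K)$ obtained by restricting the local parameters of $\pi'$. Let $\Sigma$ be a finite set of finite places of $E$. We require that it contains the places where $\pi'$ or $L$ ramifies, and one place that splits completely in $L$.

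There is a unitary Hecke character $\chi_0$ of $K$ such that $\chi_0\chi'$ is regular for every unitary $\chi'$ unramified above $\Sigma$. Indeed, we may prescribe $\chi_0$ freely on the local units above $\Sigma$. At the split place, we choose four characters whose six pairwise products are distinct. At a place $v$ with decomposition group $A_4$, we pick $g\ne1$ in the Klein subgroup and $x\in L_v^\times$ such that the unit $\N_{L_v/K_v}(gx/x)$ is not $1$. We make $\chi_0$ nontrivial on this unit. The stabilizer of $(\chi_0\chi')_v\circ\N_{L_v/K_v}$ in the Klein subgroup is then proper and normalized by a $3$-cycle, and so it is trivial.

For $\chi=\chi_0\chi'$, Lemma~\ref{l:induction} and the inductivity of local factors give
\[
L(s,\Pi\otimes\chi)=L(s,\pi'\times\Xi),
\]
and likewise for the contragredients and the global $\varepsilon$-factors. By Rankin--Selberg theory for $\GL_2\times\GL_4$, these $L$-functions are entire, are bounded in vertical strips, and satisfy the standard functional equation \cite{CKM}. The converse theorem \cite[\S2]{CKPSS} states that these properties, for all $\chi'$ unramified above $\Sigma$, imply that $\Pi$ agrees away from $\Sigma$ with an automorphic representation. Thus $\pi'$ has a weak base change to $K$. With $E=\Q$, this settles the case of $A_4$.

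\subsection{The group $S_4$}

Suppose that $\Gal(L/\Q)=S_4$ and $\Gal(L/K)=S_3$. Let $E$, $K_2$ and $K_3$ be the fixed fields of $A_4$, $\langle(123)\rangle$ and $\langle(12)\rangle$, respectively. Then $K_2/K$ is quadratic and $K_3/K$ is cubic.

The previous case, applied to $\pi_E$ and $K_2/E$, gives a cuspidal weak base change of $\pi$ to $K_2$. By strong multiplicity one it is invariant under $\Gal(K_2/K)$. It therefore descends to a cuspidal representation $\Pi$ over $K$, which we may twist by the quadratic character of $K_2/K$.

The field $K_3$ is reached from the cubic subfield fixed by a dihedral group of order eight by two quadratic steps. So both $\pi_{K_3}$ and $\Pi_{K_3}$ exist. Their base changes to the quadratic extension $L=K_2K_3$ both equal $\pi_L$, which is cuspidal. After possibly twisting $\Pi$, we may thus assume that $\Pi_{K_3}=\pi_{K_3}$.

Every element of $S_3$ is conjugate into $\langle(123)\rangle$ or $\langle(12)\rangle$. Hence almost every prime of $K$ lies below a prime of relative degree one in $K_2$ or in $K_3$. At almost every such prime, $\Pi$ has the required Satake parameters. This completes the proof of Proposition~\ref{p:bc}.

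\begin{thebibliography}{99}

\bibitem{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.

\bibitem{Blomer} V. Blomer, Sums of Hecke eigenvalues over values of quadratic polynomials, \emph{Int. Math. Res. Not.} (2008).

\bibitem{BH} V. Blomer and G. Harcos, The spectral decomposition of shifted convolution sums, \emph{Duke Math. J.} 144 (2008).

\bibitem{CKM} J. Cogdell, H. Kim and M. R. Murty, \emph{Lectures on automorphic $L$-functions}, Fields Institute Monographs 20, 2004.

\bibitem{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, On lifting from classical groups to $\GL_N$, \emph{Publ. Math. IH\'ES} 93 (2001).

\bibitem{Daniel} S. Daniel, On the divisor-sum problem for binary forms, \emph{J. reine angew. Math.} 507 (1999).

\bibitem{GJ} S. Gelbart and H. Jacquet, Forms of $\GL(2)$ from the analytic point of view, \emph{Proc. Sympos. Pure Math.} 33, Part 1, 1979.

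\bibitem{Greaves} G. Greaves, On the divisor-sum problem for binary cubic forms, \emph{Acta Arith.} 17 (1970).

\bibitem{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem{HKLW} T. Hulse, C. I. Kuan, D. Lowry-Duda and A. Walker, Triple correlation sums of coefficients of cusp forms, arXiv:1911.09216.

\bibitem{Huxley} M. Huxley, The large sieve inequality for algebraic number fields, \emph{Mathematika} 15 (1968).

\bibitem{Ichino} A. Ichino, Trilinear forms and the central values of triple product $L$-functions, \emph{Duke Math. J.} 145 (2008).

\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, Rel\`evement cubique non normal, \emph{C. R. Acad. Sci. Paris} 292 (1981).

\bibitem{JS} H. Jacquet and J. Shalika, On Euler products and the classification of automorphic representations I, II, \emph{Amer. J. Math.} 103 (1981).

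\bibitem{Jutila} M. Jutila, A variant of the circle method, in \emph{Sieve methods, exponential sums, and their applications in number theory}, Cambridge, 1997.

\bibitem{Kim} H. Kim, Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$, with appendices by D. Ramakrishnan and by H. Kim and P. Sarnak, \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem{KS} H. Kim and F. Shahidi, Cuspidality of symmetric powers with applications, \emph{Duke Math. J.} 112 (2002).

\bibitem{Langlands} R. Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Studies 96, 1980.

\bibitem{LP} W. H. Leung and M. Pandey, The divisor function along sums of two biquadrates, arXiv:2601.11392.

\bibitem{LRV} J. Li, S. Rydin Myerson and P. Vishe, A two-dimensional delta symbol method and its application to pairs of quadratic forms, arXiv:2411.11355.

\bibitem{Lin} Y. Lin, Triple correlations of Fourier coefficients of cusp forms, arXiv:1607.02956.

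\bibitem{Martin} K. Martin, Modularity of hypertetrahedral representations, \emph{C. R. Math. Acad. Sci. Paris} 339 (2004).

\bibitem{Mer} J. Merikoski, On primes represented by $aX^2+bY^3$, arXiv:2503.05396.

\bibitem{Munshi} R. Munshi, Shifted convolution sums for $\GL(3)\times\GL(2)$, \emph{Duke Math. J.} 162 (2013).

\bibitem{Sarnak} P. Sarnak, Asymptotic behavior of periodic orbits of the horocycle flow and Eisenstein series, \emph{Comm. Pure Appl. Math.} 34 (1981).

\bibitem{TT} N. Templier and J. Tsimerman, Non-split sums of coefficients of $\GL(2)$-automorphic forms, \emph{Israel J. Math.} 195 (2013).

\bibitem{Tunnell} J. Tunnell, Artin's conjecture for representations of octahedral type, \emph{Bull. Amer. Math. Soc.} 5 (1981).

\bibitem{Wang} J. Wang, Strong Artin conjecture for generalized octahedral representations in $\GL_3$, arXiv:2609.38231.

\bibitem{Woo} K. Woo, Sums of Hecke eigenvalues along polynomial sequences and base change for $\GL(2)$, arXiv:2604.18923.

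\end{thebibliography}

\end{document}
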